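\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ka}{\mathcal A}
\newcommand{\kf}{\mathcal F}
\newcommand{\kk}{\mathcal K}
\newcommand{\kn}{\mathcal N}
\newcommand{\kp}{\mathcal P}
\newcommand{\kt}{\mathcal T}
\newcommand{\IC}{\mathbb C}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\Db}{{\rm D}^{\rm b}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\gr}{gr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{C\u{a}ld\u{a}raru's conjecture with finite symmetry\\ and over non-closed fields}
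\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\pagestyle{plain}

Huybrechts and Stellari \cite{HS2} proved that every orientation preserving Hodge isometry between the Mukai lattices of two projective twisted K3 surfaces comes from a Fourier--Mukai equivalence. We prove that the equivalence can be chosen to respect any finite group of autoequivalences, or any field of definition, that the isometry respects. We also determine all such choices.

For a K3 surface $X$ with a rational B-field $B$ put $\Lambda:=\widetilde H^{1,1}(X,B,\IZ)$. Consider the vectors in $\Lambda_\IC$ whose real and imaginary parts span a positive plane, and let $\Omega$ be the component containing $\exp(B+i\omega)$ for ample $\omega$. Let $\Omega_0\subset\Omega$ be the complement of the hyperplanes orthogonal to the $(-2)$-classes of $\Lambda$.

\begin{theorem}\label{main}
Let $X,X'$ be projective K3 surfaces with rational B-fields $B,B'$ and Brauer classes $\alpha,\alpha'$, and let $G$ be a finite group.

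{\rm i)} Let $\rho:G\to\Aut\Db(X,\alpha)$ and $\rho':G\to\Aut\Db(X',\alpha')$ be any homomorphisms. Every $G$-equivariant orientation preserving Hodge isometry
$$g:\widetilde H(X,B,\IZ)\cong\widetilde H(X',B',\IZ)$$
is induced by a Fourier--Mukai equivalence $\Phi$ with $\Phi\circ\rho(\gamma)\cong\rho'(\gamma)\circ\Phi$ for all $\gamma\in G$. The isomorphism classes of such $\Phi$ form a torsor under $\pi_1(\Omega_0^G)$.

{\rm ii)} An action of $G$ on $\widetilde H(X,B,\IZ)$ by Hodge isometries lifts to a homomorphism $G\to\Aut\Db(X,\alpha)$ if and only if $\Lambda^G$ has two positive directions and is not orthogonal to any $(-2)$-class of $\Lambda$. The lift is unique up to conjugation by a cohomologically trivial autoequivalence.
\end{theorem}

\begin{theorem}\label{fields}
Let $(X,\alpha)$ and $(X',\alpha')$ be twisted K3 surfaces over a subfield $k\subset\IC$, and let $g$ be an orientation preserving Hodge isometry between their Mukai lattices. Then $g$ is induced by a $k$-linear Fourier--Mukai equivalence $\Db(X,\alpha)\cong\Db(X',\alpha'c)$, for some $c\in{\rm Br}(k)$, if and only if $g\otimes\IQ_\ell$ is Galois equivariant. The complex lifts of $g$ obtained in this way then form a torsor under $\pi_1(\Omega_0^{\rm Gal})$.
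\end{theorem}

The Galois action is described in Section \ref{Exas}. The class $c$ has to be allowed, since $\alpha'$ and $\alpha'c$ give the same Galois module.

Both results follow from a fixed point theorem for the distinguished component $\Sigma$ of the space of Bridgeland stability conditions on $\Db(X,\alpha)$.

\begin{theorem}\label{fixed}
Every autoequivalence preserves $\Sigma$. If a group $G$ of linear or semilinear autoequivalences acts on $\Sigma$ through a finite group, then $\Sigma^G$ is non-empty and contractible.
\end{theorem}

The closest earlier result is due to Fan and Lai \cite{FL}, who found fixed points for untwisted K3 surfaces of Picard number one. They also treat groups that are finite only modulo shifts, which we do not. Huybrechts \cite{Hu} classified the symplectic groups that are assumed to fix a stability condition, and the `if' in Theorem \ref{main}, ii) is his argument. Equivariant and arithmetic derived equivalence of K3 surfaces were studied by Hassett and Tschinkel \cite{HT}.

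For trivial $G$, Theorem \ref{fixed} is the strong form of Bridgeland's conjecture \cite{Br1}. It was proved in Picard number one in \cite{BB} and in the absence of spherical objects in \cite{HMS}. Fan, Lee and Li \cite{FLL} reduce contractibility to a convexity property of masses and announce a proof of that property. Ouchi \cite{Ou} reduces connectedness to the preservation of $\Sigma$ and reports proposed proofs of the conjecture. We claim no priority for this case, but we prove it along the way. The equivariant statement needs more than contractibility, since a finite group acting on a contractible manifold may have no fixed point.

We shall use the following known results. Stability conditions are numerical and have the support property, and central charges are viewed in $\Lambda_\IC$ via the Mukai pairing. All linear equivalences are of Fourier--Mukai type \cite{CS}.

\begin{theorem}\label{known}
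{\rm i)} {\rm\cite{Br1,HMS}} The central charge defines a covering $\pi:\Sigma\to\Omega_0$. The cohomologically trivial autoequivalences preserving $\Sigma$ act simply transitively on its fibres. A stability condition for which all $k(x)$ are stable of the same phase lies in $\Sigma$, and is determined by this phase and its central charge.

{\rm ii)} {\rm\cite{To,BM}} For $\sigma\in\Sigma$, semistability is open in families and every $(-2)$-class is the Mukai vector of a semistable object.

{\rm iii)} {\rm\cite{HS2,Re}, \cite[Thm.\ 2.12]{BM}} A Hodge isometry is induced by an equivalence if and only if it preserves the orientation. The equivalence can then be chosen to respect the distinguished components.
\end{theorem}

Our proof builds $\Sigma$ from sublevel sets of a mass function, and shows that their local pieces are glued along trees. Using Harder--Narasimhan filtrations to contract $\Sigma$ goes back to \cite{BB}, and convexity of masses is the theme of \cite{FLL}. The main difficulty lies near the hyperplanes missing from $\Omega_0$. It is dealt with in the last section.

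\section{Examples}\label{Exas}

i) An Enriques surface with K3 cover $X$ gives an action of $G=\IZ/2\IZ$. Theorem \ref{main} shows that the centralizer of the covering involution in $\Aut\Db(X)$ is an extension of the group of equivariant orientation preserving Hodge isometries by $\pi_1(\Omega_0^G)$.

\medskip

ii) By Theorem \ref{fixed}, the hypothesis of a fixed stability condition in \cite{Hu} can be dropped. The finite groups of symplectic autoequivalences of projective K3 surfaces are therefore exactly the subgroups of the Conway group ${\rm Co}_0$ that fix a sublattice of rank at least four of the Leech lattice.

\medskip

iii) The reflection in a $(-2)$-class has no lift of finite order. Also, Theorem \ref{main}, i) fails for $G=\IZ$: the functors ${\rm id}$ and $[2]$ agree on cohomology and are not conjugate.

\medskip

iv) Let $(X,\alpha)$ be defined over $k\subset\IC$. Then $G=\Aut(\IC/k)$ acts on $\Db(X_\IC,\alpha)$ by semilinear autoequivalences, and on $\Lambda$ through a finite group. Choose a locally free twisted sheaf $V\ne0$ over $k$ and put $B_V:={\rm c}_1^B(V)/{\rm rk}(V)$. Multiplication by $\exp(-B_V)$ identifies $\widetilde H(X_\IC,B,\IZ)\otimes\IQ_\ell$ with $\bigoplus H^{2i}(X_{\bar k},\IQ_\ell(i))$, and this defines the Galois action. In these coordinates Mukai vectors and cohomological Fourier--Mukai transforms are given by algebraic cycle classes \cite[Sect.\ 3]{HS2}. Hence
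$$(\gamma\Phi\gamma^{-1})_*=\gamma\Phi_*\gamma^{-1}.$$
For an ample class $H$ over $k$ and $t\gg0$, the geometric stability condition with central charge $\exp(B_V+itH)$ is fixed by $G$. Thus $G$ acts on $\Sigma$ through its finite image in ${\rm O}(\Lambda)$.

\section{Masses}\label{Masses}

Put $D:=\Db(X,\alpha)$. In this section and the last one, $\Sigma$ may be replaced by its image under any autoequivalence.

For $\sigma=(Z,\kp_\sigma)$ and $E\in D$ let $E_{>\theta}\to E$ be the part of the Harder--Narasimhan filtration of phases $>\theta$. Write $|z|_1:=|\Re z|+|\Im z|$ and set
$$u_\theta(E):=\Im\bigl(e^{-i\pi\theta}Z(E_{>\theta})\bigr),\qquad\lambda_\theta:=u_\theta+u_{\theta+1},$$
$$m_E(\sigma):=\sum_{\theta\in\frac12\IZ}\lambda_\theta(E)=\sum_i|Z(A_i)|_1,$$
where the $A_i$ are the stable factors of $E$. A \emph{mass} is a positive real linear combination $m$ of functions $m_E$.

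\begin{lemma}\label{convex}
{\rm i)} If $E'\to E\to E''$ is a triangle with $E'\in\kp_\sigma(>\theta-1)$ and $E''\in\kp_\sigma(\le\theta+1)$, then $\Im(e^{-i\pi\theta}Z(E'))\le u_\theta(E)$.

{\rm ii)} The functions $\lambda_\theta(E)$ and $m_E$ are subadditive on triangles. They are convex on every open subset of $\Sigma$ that $\pi$ maps isomorphically onto a convex set.
\end{lemma}

\begin{proof}
Take cohomology for the heart $\kp_\sigma(\theta,\theta+1]$, on which $\Im(e^{-i\pi\theta}Z)\ge0$. The long exact sequence gives $[E_{>\theta}]-[E']=[H^0E/H^0E']+[H^1E']$, which proves i). Since $\lambda_\theta(E)=\Im(e^{-i\pi\theta}Z(H^0E))$, it also gives subadditivity. By i), $u_\theta(E)$ is locally the maximum of the linear functions defined by the truncations of $E$ for nearby stability conditions. So it is convex.
\end{proof}

Fix $Z_0\in\Omega$. The $(-2)$-classes orthogonal to $Z_0$ form a root system $R$ of ADE type, possibly reducible or empty. The other classes $\gamma\ne0$ with $\gamma^2\ge-2$ will be called \emph{heavy}. A stable object is \emph{light} if its class is in $R$, and \emph{heavy} otherwise (compare \cite{BPPW}).

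Changing the sign of the pairing on the orthogonal complement of the plane of $Z_0$ gives a Euclidean norm $\|\cdot\|$. The ratio $|Z_0(\gamma)|/\|\gamma\|$ has a positive lower bound on heavy classes. So, given $0<\varepsilon\le1/20$, a sufficiently small ball $U'$ around $Z_0$ satisfies
$$|Z(\gamma)-Z'(\gamma)|\le\varepsilon|Z(\gamma)|\quad\text{and}\quad|Z(\beta)|<|Z(\gamma)|$$
for all $Z,Z'\in U'$, $\beta\in R$ and heavy $\gamma$. Let $C$ be a component of $\pi^{-1}(U')$. The \emph{ray} from $\sigma\in C$ to $w\in U'\cap R^\perp$ is the lift $\sigma_s$, $0<s\le1$, of $Z_s=w+s(Z-w)$ with $\sigma_1=\sigma$.

\begin{lemma}\label{rays}
{\rm i)} Along a ray, the largest and smallest phase of any object change by at most $\varepsilon$. The functions $\lambda_\theta(E)$ and $m$ have limits $\bar\lambda_\theta(E)$ and $\bar m(w)$ that do not depend on $\sigma\in C$. Moreover, $\bar m(w)\le e^{\kappa\|Z-w\|}m(\sigma)$ with $\kappa$ depending only on $U'$.

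{\rm ii)} Near the end of a ray the stable factors $A_i$ of $E$ and their order are constant. In particular, $\bar m_E(w)=\sum|w(A_i)|_1$.

{\rm iii)} The objects with only light $\sigma$-stable factors form a thick subcategory $\kn\subset D$, independent of $\sigma\in C$.

{\rm iv)} Let $\sigma,\sigma'\in C$, and let $E$ be isomorphic in $D/\kn$ to an object of $\kp_\sigma(>\theta)$. A heavy stable quotient of the last $\sigma'$-Harder--Narasimhan factor of $E$ has phase $>\theta-3\varepsilon$. The dual statement holds for subobjects of the first factor.
\end{lemma}

\begin{proof}
i) The stable factors at one value of $s$ remain stable nearby. The light ones keep their phase, and their charge is proportional to $s$. For the heavy ones, the derivative of $\log Z_s$ is bounded by $\varepsilon$ and by a constant times $\|Z-w\|$. Together with subadditivity, this gives local bounds that integrate to the two estimates. The rays near a given one sweep out an open convex set with $w$ in its closure, and a convex function has the same limit along all segments from the interior to $w$. Since $C$ is connected, the limits do not depend on the ray.

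ii) The mass of $E$ is bounded on the ray, so only finitely many classes occur as stable factors. For small $s$ the signs of $\Im(Z_s(\gamma)\overline{Z_s(\gamma')})$ are constant for these classes. The ordered stable factors are then locally constant.

iii), iv) A light stable object stays stable along a ray. Indeed, if it became strictly semistable, its factors would be light and would have equal phases for nearby $s$ as well. So objects with only light factors lie in $\kn:=\{E:\bar m_E(w)=0\}$. By subadditivity $\kn$ is thick, and $\bar\lambda_\theta(E)$ depends only on the image of $E$ in $D/\kn$.

Let $A$ be a heavy quotient as in iv), of phase $\phi$, and put $\vartheta:=\phi-1+2\varepsilon$. Along the ray from $\sigma'$, the object $A$ is a quotient of $H^0E$ in the heart $\kp(\vartheta,\vartheta+1]$. Hence $\bar\lambda_\vartheta(E)>0$. Computing this limit along the ray from $\sigma$ gives $\vartheta+1>\theta-\varepsilon$, which is iv). The inequality $\bar\lambda_\vartheta(E)>0$ also shows that an object of $\kn$ has no such quotient. Induction on the number of stable factors now proves iii).
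\end{proof}

Let $\Pi$ be the derived preprojective algebra of type $R$. Its finite-dimensional derived category has a contractible space of stability conditions \cite{AMY}. This space is the universal cover of the complement $\mathfrak h_{\rm reg}$ of the root hyperplanes in $\IC R$ \cite{Br2}. The bounded t-structures correspond to the elements of the braid group, simple tilts corresponding to multiplication by a generator \cite{AMY,MY}. In particular, they form a lattice under inclusion of aisles (see \cite{De} and Lemma \ref{silt}).

\begin{lemma}\label{local}
The category $\kn$ is equivalent to ${\rm D}_{\rm fd}(\Pi)$. The component $C$ is the part of $R^\perp\times\Stab(\kn)$ lying over $U'$. If $G$ is as in Theorem \ref{fixed} and preserves $Z_0$ and $C$, then $C^G$ is non-empty and contractible.
\end{lemma}

\begin{proof}
Choose $\sigma\in C$ with $\Im Z\ne0$ on $R$. The heart $\kn\cap\kp_\sigma(0,1]$ has finite length. Its simple objects $S_i$ are spherical, have $\Im Z(S_i)>0$, and satisfy $\chi(S_i,S_j)\le0$ for $i\ne j$. By Theorem \ref{known}, ii) their classes generate $R$, so they form a basis of simple roots. The Ext-algebra of $S:=\bigoplus S_i$ is thus the zigzag algebra. It is intrinsically formal and Koszul dual to $\Pi$ \cite{EL,LW}, which proves the first claim.

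Restriction maps $C$ to the part of $R^\perp\times\Stab(\kn)$ over $U'$. This is a map of connected coverings with contractible target, hence an isomorphism.

The group $G$ acts on the lattice of t-structures with finite orbits, and it fixes the meet of an orbit. It permutes the simple objects of that heart by diagram automorphisms. So it fixes the stability condition that gives them all the charge $i$. The space $\mathfrak h_{\rm reg}^G$ is the hyperplane complement of the folded Coxeter group, and is aspherical \cite{De}. By \cite{Mi,Cr}, the map $\pi_1(\mathfrak h_{\rm reg}^G)\to\pi_1(\mathfrak h_{\rm reg})^G$ is bijective. Hence $\Stab(\kn)^G$ is the universal cover of $\mathfrak h_{\rm reg}^G$, and $C^G\simeq\Stab(\kn)^G$ is contractible.
\end{proof}

Write $w(\sigma)$ for the projection of the central charge to $R^\perp$. The product description shows that $\bar m$ is convex on $U'\cap R^\perp$. The next two statements will be proved in the last section.

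\begin{proposition}\label{connect}
There is a ball $U\subset U'$ around $Z_0$, the ratio of the radii depending only on $R$, with the following property. Let $m$ be a mass, $c\in\IR$, and $K_0\subset U\cap R^\perp$ open and convex. Then all points over $U$ of the set
$$\{\sigma\in C: w(\sigma)\in K_0,\ m(\sigma)<c\}$$
lie in one connected component of this set.
\end{proposition}

Such a ball $U$ will be called \emph{small}.

\begin{proposition}\label{descent}
Let $F_1,F_2$ be simple twisted sheaves with $\Ext^*(F_1,F_2)=0$ and Mukai vectors $v_1,v_2$ of positive square. Put $m:=\sum m_{F_k}/\sqrt{v_k^2}$. Let $A_i$ be the heavy stable factors of $F_1$ and $F_2$ near the end of a ray in $C$ to $Z_0$, and put $a_i:=1/\sqrt{v_k^2}$ for a factor of $F_k$. Then there is a vector
$$\dot Z\equiv\sum_i a_i\frac{Z_0(A_i)}{|Z_0(A_i)|_1}\,v(A_i)\mod\IC R$$
such that for small $s>0$
$$\liminf_{\sigma\in C,\ \pi(\sigma)\to Z_0+s\dot Z}m(\sigma)\le\bar m(Z_0)+2s.$$
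\end{proposition}

\section{The proof}

For $Z\in\Omega$ let $\nu(Z)>0$ be the fourth root of the Gram determinant of $(\Re Z,\Im Z)$.

\medskip

{\bf 1st step.} We show that the image $\Sigma'$ of $\Sigma$ under an autoequivalence equals $\Sigma$.

Let $V$ be a locally free twisted sheaf of minimal rank $r>0$. The generic fibre of $\mathcal End(V)$ is a division algebra. A maximal destabilizing subsheaf of positive slope would be nilpotent, so $\mathcal End(V)$ is slope semistable. By the Mehta--Ramanathan theorem, $V$ is then semistable on a general smooth curve in a sufficiently ample linear system $|H|$. By \cite{Fa} there is a non-zero bundle $F_2$ on this curve with $\Ext^*(V,F_2)=0$. After a general deformation, $F_2$ is stable.

Let $F_1\subset V$ be the kernel of a surjection onto a sum of skyscraper sheaves at distinct points off the curve. Take enough points to have $v_1^2>4r^2$. Both sheaves are simple and $\Ext^*(F_1,F_2)=0$. We claim that
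\begin{equation}\label{lattice}
\gamma\ne0,\ \gamma^2\ge-2,\ \langle\gamma,v_2\rangle=0,\ |\langle\gamma,v_1\rangle|\le r\quad\Longrightarrow\quad\gamma=\pm(0,0,1).
\end{equation}
Indeed, the orthogonal complement of $v_1$, $v_2$ and $(0,0,1)$ is negative definite. So a class of rank $n$ as in \eqref{lattice} has $\gamma^2\le2|n|-n^2v_1^2/r^2$, which forces $n=0$. Its degree two part is then orthogonal to $H$ and of square $\ge-2$, hence zero.

Take $m$ as in Proposition \ref{descent} and let $c:=\inf_{\Sigma'}m/\nu$. Choose a minimizing sequence $\sigma_n$ with $\nu=1$. The charges $Z_n$ are bounded on the positive plane $\langle v_1,v_2\rangle$. Since $\Re Z_n$ and $\Im Z_n$ have positive square, the $Z_n$ are bounded, and we may assume $Z_n\to Z_0\in\Omega$. By Lemma \ref{rays}, i), the values $\bar m(Z_0)$ for the components containing the $\sigma_n$ tend to $c$. By part ii) they lie in a finite set. Thus $\bar m(Z_0)=c$ for some component $C$.

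Let $p_i$ be the projection of $v(A_i)$ to the plane of $Z_0$. Differentiating the Gram determinant gives
$$d\log\nu(\dot Z)=\frac12\sum a_i\frac{\|p_i\|^2}{|Z_0(A_i)|_1}.$$
Proposition \ref{descent} and the definition of $c$ give $c\cdot d\log\nu(\dot Z)\le2$. As $c=\sum a_i|Z_0(A_i)|_1$, the Cauchy--Schwarz inequality yields $\sum a_i\|p_i\|\le2$.

On the other hand, the projection of $v_k$ has norm at least $\sqrt{v_k^2}$, with equality only if $v_k$ lies in the plane. So equality holds throughout, and the plane of $Z_0$ is $\langle v_1,v_2\rangle$. By \eqref{lattice}, $R=\emptyset$, so the ray ends at a stability condition $\sigma\in\Sigma'$. The factors of each $F_k$ have phases congruent modulo $2$. By Serre duality there are no extensions between semistable objects whose phases differ by $2$ or more. Hence $F_1$ and $F_2$ are $\sigma$-semistable.

Using the action of $\widetilde{\rm GL}{}_2^+(\IR)$, we may assume $Z=\pm v_1+iv_2$. An even shift of $F_2$ lies in the heart $\kp_\sigma(0,1]$. Between objects of this heart only $\Ext^0$, $\Ext^1$ and $\Ext^2$ occur, so for every $E$
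$$\sum_n\Im Z(H^nE)=\sum_n\langle v_2,v(H^nE)\rangle\le\dim\Ext^*(F_2,E).$$
The same holds for $\Re Z$, the heart $\kp_\sigma(-\frac12,\frac12]$ and $F_1$. If $x$ avoids the curve and the chosen points, the stable factors of $k(x)$ therefore satisfy $\sum|\Im Z|=0$ and $\sum|\Re Z|\le r$. By \eqref{lattice}, $k(x)$ is stable.

Since semistability is open, we can move the curve and the points off any given $x$. So all $k(x)$ are stable. Their phase is locally constant, hence constant, and $\sigma\in\Sigma$.

\medskip

{\bf 2nd step.} We prepare two topological tools. \emph{Acyclic} will mean non-empty with trivial reduced integral homology. From now on $G$ is as in Theorem \ref{fixed}. Call a $G$-space \emph{good} if its components are acyclic and each $G$-stable component has acyclic fixed locus. A manifold is good if each compact subset lies in a good invariant open subset.

Suppose $M=M'\cup M''$ with $M'$, $M''$ and $M'\cap M''$ open, invariant and good. Form the graph whose vertices are the components of $M'$ and of $M''$, and whose edges are those of $M'\cap M''$. By Mayer--Vietoris, $M$ has the homology of this graph. Moreover,
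\begin{equation}\label{tree}
H_1(M)=0\quad\Longrightarrow\quad M\text{ is good}.
\end{equation}
Indeed, a stable component of $M$ then corresponds to a tree, on which $G$ acts through a finite group without inversions. The fixed subgraph is a non-empty tree, and the fixed locus is glued along it from acyclic pieces.

The second tool is the bumping method of Andreotti and Grauert \cite{AG}. Let $\Gamma\subset{\rm O}(\Lambda)$ preserve an open subset $O\subset\Omega$ and a continuous function $h$ on $O$. Let $p:M\to O$ be continuous, with each $p(M)\cap\{h\le t\}$ relatively compact in $O$.

Cover the closure of such a set by finitely many small balls $U_i$ centred in it. As $\Gamma$ acts properly, we may assume that each element either fixes the centre of $U_i$ or moves $U_i$ off itself. Choose smooth invariant $\chi_i\ge0$ supported in $\Gamma U_i$, with sum at most $1$ everywhere and equal to $1$ on this compact set. For small $\eta$ we pass from $\{h<t\}$ to $\{h<t+\eta\}$ through the sets $\{h-\eta(\chi_1+\dots+\chi_i)<t\}$.

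This gives an exhaustion $\emptyset=M_0\subset M_1\subset\cdots$ of $M$, which can be made to include a prescribed sublevel set. We have $M_j=M_{j-1}\cup V_j$. Both $V_j$ and $V_j\cap M_{j-1}$ are preimages of sets
\begin{equation}\label{bump}
\Gamma U\cap\{h'<t\},
\end{equation}
where $U$ is one of the balls and $h'-h$ is smooth, invariant and as $C^2$-small on $U$ as we wish.

\medskip

{\bf 3rd step.} Fix a $G$-invariant mass $m=\sum m_{E_i}$ such that the classes of the $E_i$ span $\Lambda_\IQ$. Let $U$ be a small ball with $Z_0,R,U',C$ as before. Let $K\subset U$ be open, convex and invariant under the Weyl group $W(R)$. We claim:

\smallskip
\emph{The set $M:=C\cap\pi^{-1}(K)\cap\{m<c\}$ is empty or acyclic. If it is non-empty and $G$ preserves $Z_0$, $C$ and $K$, then $M^G$ is acyclic.}
\smallskip

If $G$ does not preserve these data, replace it by the trivial group. We use induction on the rank of $R$. For $R=\emptyset$ the set $M$ is convex. In general put $K_0:=K\cap R^\perp$. Averaging over $W(R)$ shows that $K_0$ is also the projection of $K$.

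Suppose first that $\bar m(w)<c$ for some $w\in K_0$. By convexity we may take $w$ fixed by $G$. Each ray to $w$ meets $M$ in a non-empty interval ending at $w$. So $M\simeq C$ and $M^G\simeq C^G$, and Lemma \ref{local} applies.

Suppose now that $\bar m\ge c$ on $K_0$. A compact subset of $M$ lies in $\{m<c'\}$ for some $c'<c$, and over a compact convex set $Q\subset K$. We take $Q$ invariant under the finite group $\Gamma\subset{\rm O}(\Lambda)$ generated by $W(R)$ and $G$. Let $O\subset U'$ be the preimage of $K_0$ under the projection and put
$$M':=C\cap\pi^{-1}(O)\cap\{m<c'\}.$$
By Lemma \ref{rays}, i), $\pi(M')$ has positive distance from $R^\perp$. Apply the bumping method to $M'$ and
$$h(Z):=N\,{\rm dist}(Z,Q)+{\rm dist}(Z,\partial O)^{-1}+\|Z-Z_0\|^2.$$
For $N\gg0$ there is a $t_0$ with $Q\subset\{h<t_0\}\subset K$.

The function $h$ is uniformly convex, so the sets \eqref{bump} are convex in each ball. The centres of the balls have root systems of smaller rank. By induction, $V_j$ and $V_j\cap M_{j-1}$ are good, and the inclusion is injective on components. Hence $H_i(M_j,M_{j-1})=0$ for $i\ge1$. So $H_1(M_j)=0$, all $M_j$ are good by \eqref{tree}, and $\pi_0(M_j)\to\pi_0(M')$ is injective. By Proposition \ref{connect}, the good set $M'\cap\{h<t_0\}\subset M$ is connected. It contains the given compact set, and the claim follows.

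\medskip

{\bf 4th step.} We show that each component of $\Sigma^G$ is contractible. Take $h:=-4\log\nu$ on $O=\Omega$, and let $\Gamma$ be the stabilizer of $\Omega$ in ${\rm O}(\Lambda)$. Central charges are bounded on $\{m<1\}$, so the compactness condition of the second step holds there.

If $\Re Z_0,\Im Z_0$ are orthonormal, write nearby points as $(1+s)Z_0+n$. Here $s$ is a real $2\times2$ matrix and $n$ is orthogonal to the plane of $Z_0$. Then
$$h=-2\,{\rm tr}(s)+{\rm tr}(s^2)+\|n\|^2+\text{terms of order at least three}.$$
The Hessian is thus positive definite on the kernel of the linear form $l:=s_{12}-s_{21}$, which is invariant under the stabilizer of $Z_0$. The action of ${\rm GL}_2^+(\IR)$ provides such a form at every point. Therefore, if the balls are small enough, each set $K=U\cap\{h'<t\}$ in \eqref{bump} meets the level sets of $l$ in convex sets.

Let $Q\subset K$ be compact and invariant under the stabilizer of the centre. Thicken the convex hulls of the slices of $Q$ slightly. In this way $Q$ is covered by invariant open convex sets $K_i\subset K\cap l^{-1}(I_i)$, for a finite chain of intervals $I_i$ of which only consecutive ones meet. The third step applies to the $K_i$ and to the $K_i\cap K_{i+1}$. In each $C$ the resulting graph is a subgraph of a line. So by \eqref{tree},
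\begin{equation}\label{pieces}
\text{the part of $\Sigma\cap\{m<1\}$ over a set \eqref{bump} is good.}
\end{equation}

Let $\Sigma_1$ be a component of $\Sigma^G$, and let $Y$ be any connected covering of $\Sigma_1/[2]$. Non-trivial shifts move each $C$ off itself, since they shift the functions $\theta\mapsto\bar\lambda_\theta(E)$. By Lemma \ref{local}, the part of $Y$ over $U'$ is therefore a disjoint union of copies of sets $C^G$. Apply the bumping method to $Y\cap\{m<1\}$, which is homotopy equivalent to $Y$ by scaling. By \eqref{pieces}, $V_j$ and $V_j\cap M_{j-1}$ have acyclic components. We conclude that
$$H_i(Y)=0\quad\text{for all }i\ge2.$$

In particular, $\Sigma_1/[2]$ is aspherical. Rotation of phases is a circle action on it, so its fundamental group is $\pi_1(\Sigma_1)\times\IZ$. If $A\subset\pi_1(\Sigma_1)$ is cyclic, the covering with group $A\times\IZ$ has $H_2\cong A$. So $A$ is trivial, and $\Sigma_1$ is contractible.

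\medskip

{\bf 5th step.} It remains to see that $\Sigma^G$ has exactly one component. By the fourth step for the trivial group, $M:=\Sigma\cap\{m<1\}$ is contractible. For its exhaustion we have $H_2(M,M_j)=0$ by \eqref{pieces}, and hence $H_1(M_j)=0$. By \eqref{tree} and induction, all $M_j$ are good, and so is $M$. Thus $\Sigma^G\simeq M^G$ is acyclic. This proves Theorem \ref{fixed}.

\medskip

{\bf 6th step.} We deduce Theorems \ref{main} and \ref{fields}. The set $\Omega_0^G$ is non-empty exactly under the condition in Theorem \ref{main}, ii). It is then connected, being the complement of a locally finite union of complex hyperplanes in the connected manifold $\Omega^G$. The fixed locus $\Sigma^G$ is open and closed in $\pi^{-1}(\Omega_0^G)$. By Theorem \ref{fixed}, it is thus the universal cover of $\Omega_0^G$.

Choose $\sigma=(Z,\kp)\in\Sigma^G$. By Theorem \ref{known} and the first step, $\Phi\mapsto\Phi\sigma$ is a bijection from the set of all lifts of $g$ to the fibre over $gZ$ of the distinguished component $\Sigma(X')$. For $\gamma\in G$, the functor $\rho'(\gamma)\Phi\rho(\gamma)^{-1}$ is again a lift of $g$, and it corresponds to $\rho'(\gamma)\Phi\sigma$. So the equivariant lifts correspond to the fibre of $\Sigma(X')^G$ over $gZ$. This proves Theorem \ref{main}, i), and also necessity and uniqueness in ii).

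Conversely, if $G$ fixes $Z\in\Omega_0$, then it preserves the orientation. Choose $\sigma$ over $Z$ and lift each element to the unique autoequivalence fixing $\sigma$. This is a homomorphism.

In Theorem \ref{fields}, necessity follows from Example iv). If $g$ is Galois equivariant, the argument just given applies to $G=\Aut(\IC/k)$. It shows that the lifts whose kernel $\mathcal E$ is isomorphic to all its conjugates form a torsor under $\pi_1(\Omega_0^G)$. Simple twisted complexes on $X\times X'$ without negative self-extensions form a $\mathbb G_m$-gerbe over an algebraic space locally of finite type over $k$ \cite{Li,Re}. The point $[\mathcal E]$ is isolated, because $\Ext^1(\mathcal E,\mathcal E)=0$. Being invariant, it is $k$-rational. The fibre of the gerbe defines $c\in{\rm Br}(k)$, and the universal complex is an $\alpha^{-1}\boxtimes\alpha'c$-twisted kernel over $k$. It defines an equivalence, since it does so over $\IC$. \qed

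\section{Filtered complexes and their Euler characteristics}

We now prove Propositions \ref{connect} and \ref{descent}. The idea is to encode a point of $\Stab(\kn)$ as an object, and to add two points by passing to a sufficiently non-split extension of these objects. All categories and functors are taken with their dg enhancements.

\medskip

{\bf 1.} Let $\kk:={\rm per}(\Pi)\supset\kn$ and $\kt:=\kk/\kn$. We recall some facts from \cite{AMY,IY,MY}. Both categories are Hom-finite and Krull--Schmidt. One has $\Hom(N,P)^*\cong\Hom(P,N[2])$ for $N\in\kn$ and $P\in\kk$. The category $\kt$ is $1$-Calabi--Yau, and $\Pi$ is a basic additive generator of it. The Euler form $\chi$ of $\kn$ extends to $K_0(\kk)_\IQ=\IQ R$.

Write $A\ge A'$ if $\Hom^{>0}(A,A')=0$. An object $P$ is \emph{presilting} if $P\ge P$, and \emph{silting} if it also generates $\kk$. A silting object $H$ defines a t-structure with $\kk^{\le0}=\{A:H\ge A\}$ and $\kk^{>0}\subset\kn$. Its indecomposable summands are dual to the simple objects of the heart, and $P\ge H\ge P$ implies $P\in{\rm add}(H)$. Every bounded t-structure on $\kn$ arises in this way. Every basic silting object is the image of $\Pi$ under an autoequivalence, and between two of them there are only finitely many.

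The next lemma is a variant of an argument in \cite{AI}.

\begin{lemma}\label{silt}
If $A\ge A'$, there is a silting object $H$ with $A\ge H\ge A'$. Two silting objects $H\ge H'$ are joined by a decreasing chain of simple tilts.
\end{lemma}

\begin{proof}
Suppose $H\ge A'$ but $A\not\ge H$. Take $n\ge1$ maximal such that $\Hom(A,N[n])\ne0$ for a simple object $N$ of the heart. Then $\Hom(A,\kk^{\le-n-1})=0$. A non-zero map $A'\to N$ has cone in $\kk^{\le-1}$, so it would give $\Hom^n(A,A')\ne0$. Thus $\Hom(A',N)=0$, and the simple tilt $H'<H$ at $N$ still satisfies $H'\ge A'$.

For the first claim, add $\Pi[d]$ to $A'$ and start from $\Pi[-d]$, with $d\gg0$. For the second take $A=A'=H'$. The process stops by finiteness.
\end{proof}

A \emph{vertex} is an indecomposable presilting object together with a level $a\in\{0,1\}$. A set of vertices is a \emph{simplex} if the sums $P_0,P_1$ of its members of level $0$ and $1$ are presilting and $P_1\ge P_0\ge P_1[1]$. It is \emph{full} if both sums are silting.

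\begin{lemma}\label{link}
Every simplex is contained in a full one $(H_0,H_1)$. Any two full simplices containing it are joined by a chain of such, in which neighbours share $H_0$ or $H_1$.
\end{lemma}

\begin{proof}
Consider the silting objects $H$ with $P_0\oplus P_1\ge H\ge P_0\oplus P_1[1]$. By Lemma \ref{silt} this set is non-empty, and any two members have a common lower bound in it. So it is connected by simple tilts. If $H\ge H'$ are equal or adjacent members, choose $H_1$ with $P_1\oplus H'[-1]\ge H_1\ge P_1\oplus H$. Then $(H,H_1)$ and $(H',H_1)$ are full simplices containing the given one.
\end{proof}

\medskip

{\bf 2.} Let $\kf$ be the category of sequences $Y=(\cdots\to Y_a\to Y_{a+1}\to\cdots)$ in $\kk$ that vanish for $a\ll0$ and are constant, equal to $Y_\infty$, for $a\gg0$. Put
$$\gr_aY:=Y_a/Y_{a-1},\qquad Y(n)_a:=Y_{a+n},\qquad Y\langle n\rangle:=Y(2n)[n].$$
For $P\in\kk$, let $P_{\ge a}$ be $P$ from the index $a$ on, and let $\iota_aP$ be $P$ at the index $a$ only. Then
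\begin{gather*}
\Hom(P_{\ge a},Y)=\Hom(P,Y_a),\qquad\Hom(Y,P_{\ge a})=\Hom(Y_\infty/Y_{a-1},P),\\
\Hom(Y,\iota_aP)=\Hom(\gr_aY,P).
\end{gather*}
Let $\kf_0$ consist of the sequences in $\kn$ with $Y_\infty=0$. Following the construction of cluster categories in \cite{Am}, put $\ka:=\kf/\kf_0$. The functor $Y\mapsto Y_\infty$ descends to $\ka$, and so does the image $T_aY$ of $\gr_aY$ in $\kt$. The last adjunction descends to
$$\Hom_\ka(Y,\iota_aP)=\Hom_\kt(T_aY,P).$$

Set $H^i_\kf(Y,E):=\bigoplus_n\Hom^i_\kf(Y,E\langle n\rangle)$, define $H^i_\ka$ likewise, and write $h^i$ for the dimensions. The spaces $H^i_\kf(Y,E)$ are built from the $\Hom^{i+n}(\gr_aY,E_{a+2n})$. So they are finite-dimensional and vanish for $i\gg0$.

The category $\kf$ is that of perfect graded modules over $\Pi[z]$, and $\kf_0$ is its finite-dimensional part. Hence $\Hom(N,Y)^*\cong\Hom(Y,N(-1)[3])$ for $N\in\kf_0$ \cite[Lem.\ 4.1]{Ke}. Let $Y^{(d)}\in\kf_0$ have the terms $\tau_{\ge-d}Y_a$ for $a\le d$ and zero for $a>d$. The maps $Y\to Y^{(d)}$ are cofinal among the maps from $Y$ to $\kf_0$, and $\Hom(E,Y)=\Hom(E,Y^{(d)})$ for $d\gg0$. Passing to the limit gives a long exact sequence
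\begin{equation}\label{les}
H^{3-i}_\kf(E,Y(-1))^*\to H^i_\kf(Y,E)\to H^i_\ka(Y,E)\to H^{2-i}_\kf(E,Y(-1))^*.
\end{equation}
Thus $H^i_\ka$ is finite-dimensional, and it equals $H^i_\kf$ for $i\ll0$.

The $Y^{(d)}$ are local envelopes in the sense of \cite{Am}, and duality provides local covers. By \cite[Thm.\ 1.3]{Am}, $\ka$ has the Serre functor $Y\mapsto Y(-1)[2]$. Since $\kf_0$ has a bounded t-structure, $K_{-1}(\kf_0)=0$ \cite{AGH}. So $\ka$ is idempotent complete, and hence Krull--Schmidt.

Let $\mu(Y)$ be the number of indecomposable summands of $\bigoplus T_aY$, and put
$$|Y|:=\sum_a\dim\Hom_\kt(T_aY,\Pi),\qquad e(Y,Y'):=h^1_\ka(Y,Y')+h^1_\ka(Y',Y).$$
These numbers are invariant under the twist $\langle1\rangle$. Each of $\mu(Y)$ and $|Y|$ is bounded by a constant times the other.

We identify the vertex $P$ of level $a$ with $P_{\ge a}$. For any $P,P'\in\kk$, the space
$$H^1_\kf(P_{\ge a},P'_{\ge a'})=\bigoplus_{a+2n\ge a'}\Hom^{1+n}(P,P')$$
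injects into $H^1_\ka$, as one sees by applying $(\ )_\infty$. Together with \eqref{les}, this shows that a set of indecomposable objects $P_{\ge a}$, $a\in\{0,1\}$, is a simplex if and only if $e$ vanishes identically on it.

Only finitely many vertices $P$ satisfy a given bound on $e(\Pi_{\ge0},P)$. Indeed, the bound forces $H^n(P)=0$ for some bounded $n\ge2$. By duality, $P\cong\tau_{<n}P\oplus\tau_{>n}P$. As $P$ is indecomposable and not in $\kn$, we get $\tau_{>n}P=0$. The same argument applies to $\RHom(P,\Pi)$, so $\Pi[-d]\ge P\ge\Pi[d]$ for a bounded $d$. Now apply Lemma \ref{silt} to $P\oplus\Pi[-d]\ge P\oplus\Pi[d]$.

\begin{lemma}\label{drop}
Let $Y,Y'\in\ka$ be indecomposable.

{\rm i)} If $\mu(Y)\ge2$, there is a triangle $Y\to\widetilde Y\to Y$ with $|\widetilde Y|\le2|Y|-\mu(Y)/2$.

{\rm ii)} If $\mu(Y)=1$, $T_aY\cong T_aY'$ for all $a$, and $e(Y,Y')=0$, then $Y\cong Y'$.
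\end{lemma}

\begin{proof}
The functorial triangle $Y'(-1)\to Y'\to\bigoplus\iota_aT_aY'$ and Serre duality give an exact sequence
$$\Hom^1_\ka(Y,Y')\to\bigoplus_a\Hom^1_\kt(T_aY,T_aY')\to\Hom_\ka(Y',Y)^*.$$
By functoriality the second map sends $x$ to $f\mapsto t(Tf\circ x)$, for a linear form $t$ depending only on $Y$.

In ii) this map is injective. As $\kt$ is $1$-Calabi--Yau, a dimension count shows that $\Hom(Y',Y)\to\bigoplus\Hom(T_aY',T_aY)$ is surjective. The same holds with $Y$ and $Y'$ exchanged. The endomorphism rings are local, so $Y\cong Y'$.

For i) take $Y'=Y$. The semisimple quotient of $\prod\End(T_aY)$ is a product of matrix algebras of total size $\mu(Y)$. As $\End(Y)$ is local, we may choose bases in which the image $\bar f$ of each $f\in\End(Y)$ is a scalar plus a strictly upper triangular matrix. Each indecomposable $T\in\kt$ has a non-zero class $T\to T[1]$ killed by all radical maps. Consider the $x$ given by block matrices $\bar x$ of these classes. Then $t(Tf\circ x)={\rm tr}(q\bar f\bar x)$ for some block matrix $q$.

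Choose an invertible block matrix $u$ with $uq$ upper triangular, and take $\bar x=du$ with $d$ diagonal. The vanishing of all these traces is one linear condition on $d$. So some $x$ of rank at least $\mu(Y)-1\ge\mu(Y)/2$ lifts to $\Hom^1_\ka(Y,Y)$. For the corresponding extension, the connecting map $\bigoplus\Hom(T_aY,\Pi)\to\bigoplus\Hom^1(T_aY,\Pi)$ has this rank.
\end{proof}

\medskip

{\bf 3.} For $Y,E\in\kf$ define
\begin{gather*}
\kappa_a(E):=\sum_n(-1)^n\bigl([E_{a+2n}]-[E_{a+2n-2}]\bigr),\qquad b(Y,E):=\sum_a\chi(\gr_aY,\kappa_a(E)),\\
\delta(Y,E):=b(Y,E)+2\sum_i(-1)^i\bigl({\bf1}_{i\le0}\,h^i_\ka(Y,E)-h^i_\kf(Y,E)\bigr).
\end{gather*}
All these sums are finite.

\begin{lemma}\label{delta}
{\rm i)} The number $\delta(Y,E)$ depends only on the image of $Y$ in $\ka$. As a function of $Y$ it is invariant under $\langle1\rangle$, additive on direct sums and subadditive on triangles.

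{\rm ii)} There is a constant $c_E$ with $\delta(Y,E)\ge-c_E|Y|$ for all $Y$.

{\rm iii)} Let $P$ be a summand of a silting object $H$. Let $E'_n\to E_\infty$ be obtained from $E_{a+2n}\to E_\infty$ by modifying the source by objects of $\kn$, trivially for $|n|\gg0$. If $H\ge E'_n[n]$ and $(E_\infty/E'_n)[n-1]\ge H$ for all $n$, then
$$\delta(P_{\ge a},E)=\sum_n(-1)^n\chi\bigl(P,[E'_n]-[E'_{n-1}]\bigr).$$
\end{lemma}

\begin{proof}
i) For a triangle $Y_1\to Y\to Y_2$ in $\kf$, the two long exact sequences agree in low degrees. Hence
$$\delta(Y,E)=\delta(Y_1,E)+\delta(Y_2,E)-2\,{\rm rk}\bigl(H^0_\ka(Y_1,E)\to H^1_\ka(Y_2,E)\bigr).$$
For $Y\in\kf_0$ one has $b=2\sum(-1)^ih^i_\kf$, so $\delta=0$. Invariance under $\langle1\rangle$ follows from $\kappa_{a+2}=-\kappa_a$.

ii) Let $\bar E:=E/E(-2)$. Since $E(-2)=E\langle-1\rangle[1]$, in both categories there is an exact sequence
\begin{equation}\label{zseq}
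H^{i+1}(Y,E)\stackrel{\zeta_i}{\longrightarrow}H^i(Y,E)\to H^i(Y,\bar E)\to H^{i+2}(Y,E).
\end{equation}
Counting dimensions gives $\delta(Y,E)=\psi(Y)+h^0_\ka(Y,E)+h^1_\ka(Y,E)-{\rm rk}\,\zeta_0\ge\psi(Y)$, where
$$\psi(Y):=b(Y,E)+\sum_i(-1)^i\bigl({\bf1}_{i\le-1}\,h^i_\ka(Y,\bar E)-h^i_\kf(Y,\bar E)\bigr).$$
As in i),
$$\psi(Y)=\psi(Y_1)+\psi(Y_2)+{\rm rk}\bigl(H^{-1}_\ka(Y_1,\bar E)\to H^0_\ka(Y_2,\bar E)\bigr).$$
So $\psi(Y)\ge\sum_a\psi((\gr_aY)_{\ge a})$. For $N\in\kn$ we have $H^*_\ka(N_{\ge a},\bar E)=0$, because $\bar E$ is built from objects $\iota_{a'}P$. It follows that $\psi(N_{\ge a})=0$, and that $\psi(P_{\ge a})$ depends only on $a$ and the image of $P$ in $\kt$. Up to twist there are only finitely many indecomposable cases.

iii) Map $E$ to $(E_\infty)_{\ge-d}$ with $d\gg0$, and use \eqref{les} and the adjunction for $\iota$. This identifies $\RHom_\ka(P_{\ge a},E\langle n\rangle)$ with the fibre of
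$$\RHom_\kk(P,E_\infty)[n]\to\RHom_\kt(P,E_\infty/E_{a+2n})[n],$$
which the modification does not change. With $E'_n$ in place of $E_{a+2n}$, the $n$-th summand contributes zero to the alternating sum in $\delta$. Indeed, the first hypothesis kills $\Hom^i_\kf$ for $i>0$, and by \eqref{les} the second gives $\Hom^i_\kf=\Hom^i_\ka$ for $i\le0$. So its original contribution is $(-1)^n\chi(P,[E'_n]-[E_{a+2n}])$. Adding twice these numbers to $b$ gives the formula.
\end{proof}

\medskip

{\bf 4.} Extend $\delta$, $|\cdot|$ and $e$ linearly to finite non-negative real combinations $\xi$ of objects of $\ka$. For a vertex $P$, let $\xi(P)$ be the total multiplicity of the twists of $P$ as direct summands. A \emph{point} is a combination $\tau$ of the vertices of a simplex. Write $\xi'\preceq\xi$ if for all $E\in\kf$ and all vertices $P$
\begin{gather*}
\delta(\xi',E)\le\delta(\xi,E),\qquad|\xi'|\le|\xi|,\\
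e(P,\xi')\le e(P,\xi),\qquad e(P,\xi')-\xi'(P)\le e(P,\xi)-\xi(P).
\end{gather*}

\begin{proposition}\label{add}
{\rm i)} Let $\tau_n$ be points satisfying each inequality in $\tau_n\preceq\xi$ up to an error that tends to zero. Then a subsequence converges coefficientwise to a point $\tau\preceq\xi$.

{\rm ii)} For every $\xi$ there is a point $\tau\preceq\xi$.
\end{proposition}

\begin{proof}
i) The supports have bounded cardinality and the coefficients are bounded. After passing to a subsequence, each vertex of $\tau_n$ is either constant with convergent coefficient or leaves every finite set. In the second case its coefficient tends to zero, because $e(\Pi_{\ge0},\tau_n)$ is bounded. By Lemma \ref{delta}, ii) the inequalities survive when these vertices are dropped.

ii) By i) and homogeneity we may assume that $\xi$ is an object. A \emph{move} twists a summand, or replaces two indecomposable summands $Y_1\oplus Y_2$ by the middle term of a non-split triangle $Y_1\to Y\to Y_2$.

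A move decreases an object with respect to $\preceq$. Only the last inequality needs an argument. The summands $Y_1,Y_2$ cannot both be twists of $P$, as $e(P,P)=0$. If one of them is, then the connecting map does not kill its identity, so $e(P,\cdot)$ drops by at least one. For the same reason, a move of the second kind strictly decreases $h^1_\ka$ of the object with itself. So finitely many moves lead to a \emph{reduced} object, meaning one with $e(Y_i,Y_j)=0$ for $i\ne j$ in its decomposition into indecomposables.

Let $s$ be the infimum of $|Y|/N$ over all $N\ge1$ and all $Y$ obtained by moves from $\xi^{\oplus N}$. Given $\eta>0$, choose a reduced $Y$ with $|Y|\le N(s+\eta)$ and $N\ge1/\eta$. Apply Lemma \ref{drop}, i) inside $Y\oplus Y$ to each summand with $\mu\ge2$. The definition of $s$ shows that these summands of $Y$ have total $\mu$ at most $4N\eta$.

A summand with $\mu=1$ is, after a twist, of the form $P_{\ge a}$ with $a\in\{0,1\}$. If two of them have the same level and the same image in $\kt$, they are isomorphic by Lemma \ref{drop}, ii). Then $e(P_{\ge a},P_{\ge a})=0$, so they are vertices. Thus at most $2\,{\rm rk}(R)$ summands with $\mu=1$ are not twists of vertices.

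The vertices among the summands, divided by $N$, form a point $\tau_\eta$. The remaining summands have total size $O(N\eta)$. By Lemma \ref{delta}, ii), we get $\tau_\eta\preceq\xi$ up to errors $O(\eta)$. Now use i).
\end{proof}

\medskip

{\bf 5.} We return to $D$. By Koszul duality, $\RHom(-,S)$ identifies $\kk^{\rm op}$ with the category of dg modules over $\RHom(S,S)$ having finite-dimensional cohomology. Applying $\RHom(-,S)$ to objects of $D$, we get an exact functor $j:D\to\kk$. It is the identity on $\kn$ and is bijective on morphisms into $\kn$. By Serre duality it is also bijective on morphisms out of $\kn$.

Given a bounded t-structure on $\kn$, the fibre of $E\to\tau_{>0}jE$ has no non-zero maps to $\kn^{>0}$. Dually, taking the cone of a suitable map from $\kn^{\le0}$ kills all maps from $\kn^{\le0}$. Apply the first operation to the middle term of a roof. Lemma \ref{rays}, iv) then gives
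\begin{equation}\label{vanish}
\Hom_{D/\kn}\bigl(\kp_\sigma(>\theta+3\varepsilon),\kp_{\sigma'}(\le\theta)\bigr)=0\quad\text{for }\sigma,\sigma'\in C.
\end{equation}

A point $\tau$ with parts $\tau^0,\tau^1$ of level $0$ and $1$ defines a charge $Z_\tau:=\chi(\tau^1,\cdot)+i\chi(\tau^0,\cdot)$ on $\kn$. We view it in $\IC R\subset\Lambda_\IC$. The classes of the vertices of one level are fundamental weights for a common Weyl chamber. So each of $\|Z_\tau\|$ and $|\tau|$ is bounded by a constant times the other.

Suppose the support of $\tau$ is a full simplex $(H_0,H_1)$. Then $Z_\tau$ and the heart of $H_0$ define a stability condition on $\kn$. The heart of $H_1$ is a tilt of that heart on which $\Re Z_\tau$ is positive, so it equals $\kp(-\frac12,\frac12]$. Every stability condition with $\Re Z$ and $\Im Z$ non-zero on $R$ arises in this way. Thus a dense open subset of $C$ is a union of convex \emph{cells}, indexed by the full simplices, with coordinates $(w,\tau)$. Two cells sharing $H_0$ or $H_1$ lie in a common open convex subset of $C$, because for a fixed heart the other real component of the charge can vary freely.

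For $E\in D$ and $\sigma'\in C$ let $E^{\sigma'}$ be the sequence of $\sigma'$-truncations $E_a:=E_{>-a/2}$. Put
$$L_{\sigma'}(w,\xi):=\Im w\bigl(\kappa_0(E^{\sigma'})\bigr)+\Re w\bigl(\kappa_1(E^{\sigma'})\bigr)+\delta(\xi,jE^{\sigma'}).$$

\begin{lemma}\label{compare}
If $\sigma=(w,\tau)$ lies in a cell, then $m_E(\sigma)=\max_{\sigma'\in C}L_{\sigma'}(w,\tau)$.
\end{lemma}

\begin{proof}
Apply the two operations above to each triangle $E_a\to E\to E/E_a$, using the t-structure $\kn\cap\kp_\sigma(>-a/2)$. We obtain $E'_a\to E$ such that $E'_a$ has no maps to light objects of $\sigma$-phase $\le-a/2$, and $E/E'_a$ has none from light objects of $\sigma$-phase $>-a/2$. These are the hypotheses of Lemma \ref{delta}, iii), for $H_0$ when $a$ is even and for $H_1$ when $a$ is odd. With $Z=w+Z_\tau$ we get
$$m_E(\sigma)-L_{\sigma'}(w,\tau)=2\sum_a\Bigl(u_{-a/2}(E)-\Im\bigl(e^{i\pi a/2}Z(E'_a)\bigr)\Bigr).$$
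By Lemma \ref{rays}, iv), we have $E'_a\in\kp_\sigma(>-a/2-1)$ and $E/E'_a\in\kp_\sigma(\le-a/2+1)$. So each term is non-negative by Lemma \ref{convex}, i). For $\sigma'=\sigma$ no modification is needed and all terms vanish.
\end{proof}

For a general mass $m$ extend $L_{\sigma'}$ linearly, and put $L:=\sup_{\sigma'}L_{\sigma'}$. This function is convex in $(w,\xi)$ and monotone for $\preceq$. It equals $m$ on the cells. Taking the limit along a ray gives $L(Z_0,0)\le\bar m(Z_0)$.

\medskip

{\bf 6.} \emph{Proof of Proposition \ref{connect}.} Denote the set in question by $M$. Call a pair $(w,\tau)$ \emph{admissible} if $w\in K_0$, $\tau$ is a point, $w+Z_\tau\in U'$ and $L(w,\tau)<c$. For each full simplex containing the support of $\tau$, the corresponding cell then meets $M$ in a non-empty convex set. By Lemmas \ref{link} and \ref{convex}, all these sets lie in one component of $M$, which we denote by $[w,\tau]$. Two admissible pairs supported in a common simplex define the same component.

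Take two points of $M$ over $U$. We may assume that they are points $(w_0,\tau_0)$ and $(w_1,\tau_1)$ of cells. Let $w_t$ and $\xi_t$, $0\le t\le1$, be the linear interpolations. If $U$ is small enough relative to $U'$, then $(w_t,\tau)$ is admissible for every point $\tau\preceq\xi_t$. Let $I\ni0$ be the set of $t$ for which some such $\tau$ satisfies $[w_t,\tau]=[w_0,\tau_0]$.

The set $I$ is closed. This follows from Proposition \ref{add}, i), since the support of a limit is eventually contained in the supports of the sequence.

Let $t\in I$ with $t<1$, and let $\tau$ be a corresponding point. For small $\eta>0$, Proposition \ref{add}, ii) gives a point
$$\tau'\preceq(1-\eta)\tau+\eta\tau_1\preceq\xi_{t+\eta(1-t)}.$$
If $P$ is in the support of $\tau$, then $e(P,\tau)=0$, and so
$$\tau'(P)\ge(1-\eta)\tau(P)-\eta\,e(P,\tau_1)>0.$$
Hence $t+\eta(1-t)\in I$. It follows that $1\in I$. Finally, by the last inequality in the definition of $\preceq$, the support of any $\tau\preceq\tau_1$ contains that of $\tau_1$. So $[w_1,\tau_1]=[w_0,\tau_0]$. \qed

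\medskip

{\bf 7.} The last ingredient is a form of Mukai's inequality for extensions \cite{Mu} that remains valid on the hyperplanes.

\begin{lemma}\label{mukai}
Let $\sigma,\sigma'\in C$. Let $F$ be a finitely filtered object of $D$ such that each $\gr_aF$ lies, modulo $\kn$, in $\kp_\sigma(-\frac a2+4\varepsilon,1-\frac a2-4\varepsilon)$. Filter $E\in D$ as $E^{\sigma'}$, and let $\chi^\perp$ be the Euler form of the projections to $R^\perp$. Then
$$\Delta:=\delta(jF[-1],jE)-\sum_a\chi^\perp(\gr_aF,\kappa_a(E))\le N:=\dim\Ext^*(F,E).$$
If the underlying objects of $F$ and $E$ coincide and are not in $\kn$, then $\Delta\le N-4$.
\end{lemma}

\begin{proof}
Define $H^i_1$ and $H^i_2$ for the pair $(F,E)$ as in {\bf 2.}, using respectively the category of filtered objects of $D$ and its quotient by $\kf_0$. Write $H^i_\kf$ and $H^i_\ka$ for the groups of $(jF,jE)$. Since $j$ preserves maps from and to $\kf_0$, there is a Mayer--Vietoris sequence
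$$\cdots\to H^i_1\to H^i_2\oplus H^i_\kf\to H^i_\ka\to H^{i+1}_1\to\cdots.$$
For $i\ll0$ its connecting maps vanish and $H^i_1=H^i_2=\Ext^*(F,E)$.

By \eqref{vanish}, $H^i_2(F,\bar E)=0$ for $i<0$. So \eqref{zseq} gives $H^i_2=\Ext^*(F,E)$ for $i\le0$, and $H^1_2\subset\Ext^*(F,E)$.

For $A,A'\in D$, the argument used for \eqref{les} identifies the fibre of
$$\RHom_D(A,A')\to\RHom_\kk(jA,jA')$$
with $\RHom_{D/\kn}(A',A)^*[-2]$. Apply this to $A=\gr_aF$ and $A'=E_{a+2n}[n]$, and use \eqref{vanish}. It follows that $H^i_1\to H^i_\kf$ is bijective for $i\ge3$ and surjective for $i=2$. Let $J\subset H^2_1$ be the kernel, and let $r$ be the rank of $J\to H^2_2$.

Fix an even $d\ll0$, and let $\chi_1,\chi_\kf$ be the alternating sums of $h^i_1,h^i_\kf$ over $i\ge d$. Let $\chi_2,\chi_\ka$ be those of $h^i_2,h^i_\ka$ over $d\le i\le1$. By \eqref{zseq},
$$\sum_a\chi(\gr_aF,\kappa_a(E))=2\chi_1-N.$$
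The left hand side equals $b(jF,jE)+\sum\chi^\perp(\gr_aF,\kappa_a(E))$. The definition of $\delta$ and the Mayer--Vietoris sequence therefore give
$$\Delta=N-2(\chi_1-\chi_\kf+\chi_\ka)=N-2(\chi_2+r)=N-2(N-h^1_2)-2r.$$
This proves the first claim.

Now let the underlying objects coincide. By \eqref{vanish}, in $D/\kn$ the map $F_a\to F$ factors through $E_a$, and $E_{a-2}\to F$ factors through $F_{a-1}$. If the identity lay in $H^1_2$, then each $F_a\to F$ would factor through $E_{a-2}$. By induction $F$ would vanish in $D/\kn$. So $h^1_2<N$.

For the same reason some composite $E_a\to F\to F/F_{a-1}$ is non-zero in $D/\kn$. By the duality above, it pairs non-trivially with a map $F/F_{a-1}\to E_a[2]$ killed by $j$. This map defines an element of $J$ whose underlying map $F\to F[2]$ has non-zero trace. So $r\ge1$.
\end{proof}

\emph{Proof of Proposition \ref{descent}.} Let $0<t<1$. Round each real number $\phi$ to an adjacent element of $\frac12+\IZ$ if $|\sin\pi\phi|>t|e^{i\pi\phi}|_1$, and to the nearest integer otherwise; in the first case take the nearest such element. Filter $F_k$ by putting into $\gr_a$ those stable factors whose limiting phase along the ray rounds to $(1-a)/2$. Rounding is monotone, so this defines a filtration $F_k^t$. Only finitely many filtrations occur. After shrinking $\varepsilon$ and $U'$, they all satisfy the hypothesis of Lemma \ref{mukai}. Put
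$$\xi:=\sum_k\frac1{\sqrt{v_k^2}}\int_0^1jF_k^t[-1]\,dt,$$
and choose a point $\tau\preceq\xi$.

A heavy factor $A_i$ is rounded to the imaginary axis for a set of $t$ of measure $|\Im Z_0(A_i)|/|Z_0(A_i)|_1$. Let $\dot w$ be the projection to $R^\perp$ of the sum displayed in the proposition. Then $L_{\sigma'}(\dot w,\xi)$ is the average over $t$ of the numbers $\Delta$ for the pairs $(F_k^t,F_l^{\sigma'})$, summed with the weights $1/\sqrt{v_k^2v_l^2}$. We have $N=0$ for $k\ne l$, and $N-4=v_k^2$ for $k=l$. Hence $L(\dot w,\tau)\le2$, and
$$L(Z_0+s\dot w,s\tau)\le\bar m(Z_0)+2s.$$
Approach this point along a segment from the cell of a full simplex containing the support of $\tau$. By convexity of $L$, the claim holds with $\dot Z:=\dot w+Z_\tau$. \qed

\end{document}
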